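# Bogomolov's conjecture for moduli of vector bundles over complex function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a curve of genus $g\ge 2$ over the function field of a complex curve. We construct a canonical height on the moduli space of semistable bundles of rank $r$ and degree $0$ on $X$, starting from the second Chern character. We prove that a subvariety has dense small points if and only if it is isomonodromic. When the monodromy of $X$ has finite index in the mapping class group and $g\ge\max\{3,r^4\}$, these subvarieties are exactly the components of the loci of bundles with holonomy in a closed subgroup of $U(r)$.

**Table of Contents**

Introduction

1. Quick review of moduli of vector bundles
2. Second Chern character and theta height
3. Donaldson's Lagrangian and the canonical height
4. Asymptotic behavior of Quillen metrics
5. Small points and isomonodromic subvarieties
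6. Hodge structures over Teichmüller space
7. Subvarieties invariant under the mapping class group
8. Proof of the main theorem and torsion vector bundles

References

## Introduction

Let $B$ be a smooth projective complex curve, $K=\mathbb C(B)$, and $X$ a smooth projective geometrically connected curve of genus $g\geq 2$ over $K$. Let $\mathcal E$ be a vector bundle on a regular projective model of $X$ whose generic fiber is semistable of degree $0$. The Bogomolov–Gieseker inequality and the Hodge index theorem give
$$-\operatorname{ch}_2(\mathcal E)\ge 0 .$$
Moriwaki [Mo] proved the analogue on arithmetic surfaces. He asked whether this number is related to a canonical height on the moduli space, and whether its vanishing forces finite monodromy ([Mo], Questions E and F).

In rank one the height is that of Néron and Tate, and the strong form of the second question is Bogomolov's conjecture on subvarieties with dense small points. It was proved over number fields by Ullmo [Ul] and Zhang [Zh1]. Over function fields, following work of Gubler and Yamaki, it was proved in [GH], [CGHX] and [XY]. In this paper we treat bundles of arbitrary rank over complex function fields. We make no claim about number fields.

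Let $M_r$ be the moduli space of semistable bundles of rank $r$ and degree $0$ on $X_{\overline K}$. We identify its points with polystable bundles. For such a bundle $E$, put
$$h(E)=\inf\frac{-\operatorname{ch}_2(\mathcal E)}{[K':K]} .$$
Here $K'$ runs over the finite extensions over which $E$ is defined and $X$ has stable reduction, and $\mathcal E$ runs over the locally free extensions of $E$ to the minimal regular model of $X_{K'}$. We also put
$$\tau_N(E)=(E\oplus E^\vee)^{\otimes N},\qquad c_N=2N(2r)^{N-1}.$$

**Theorem A** (cf. §4). *The limit $\hat h(E)=\lim_{N\to\infty}h(\tau_N(E))/c_N$ exists. There is a constant $C$, depending only on $X$, such that*
$$0\le \hat h(E)\le h(E)\le \hat h(E)+C\operatorname{rk}E$$
*for polystable bundles $E$ of degree $0$ and of every rank.*

We call $\hat h$ the *canonical height*. An irreducible closed subvariety $Y\subset M_r$ *has dense small points* if $\{E\in Y(\overline K)\mid \hat h(E)<\epsilon\}$ is Zariski dense in $Y$ for every $\epsilon>0$.

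By the Narasimhan–Seshadri theorem, the moduli spaces of all smooth fibers of a model of $X$ are identified with one space of unitary representations. We call $Y$ *isomonodromic* if its fibers are locally constant as subsets of that space. For a closed subgroup $G\subset U(r)$, the representations conjugate into $G$ define a Zariski closed subset $M_r^G\subset M_r$. We call $Y$ *special* if it is an irreducible component of some $M_r^G$.

**Main Theorem.** *Let $Y\subset M_r$ be an irreducible closed subvariety.*

1. *$Y$ has dense small points if and only if $Y$ is isomonodromic.*
2. *Assume that the monodromy group of $X$ has finite index in the mapping class group and that $g\ge\max\{3,r^4\}$. Then $Y$ has dense small points if and only if $Y$ is special.*

No hypothesis is made on the reduction of $X$. By the Lefschetz theorem, the monodromy hypothesis holds for general complete intersection curves in the moduli space of curves with level structure. Some relation between $g$ and $r$ is necessary in (2), because of the quantum representations of [KS], but we do not expect our bound to be optimal.

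For $r\geq2$ the answer differs from the abelian one. The space $M_r$ itself has dense small points, although by Jordan's theorem the bundles with finite monodromy are not dense in it.

Here is an outline of the proof.

**Step 1.** We show that $h$ is the height attached to the theta bundle on the relative moduli space (§2). Donaldson's Lagrangian bounds it below by the area of a semipositive form, whose null curves are the isomonodromic deformations (§3).

**Step 2.** The Selberg zeta function bounds the difference between $h$ and this area by a multiple of the rank (§4). Hence the area equals $\hat h$.

**Step 3.** Applying $\tau_N$ makes the error negligible. An estimate of Seshadri constants and a maximum principle along the leaves then give (1) (§5).

**Step 4.** Part (2) follows from the next theorem, which concerns a single complex curve.

**Theorem B** (cf. Theorem 7.1). *Let $X_0$ be a compact Riemann surface of genus $g\ge\max\{3,r^4\}$. An irreducible subvariety of the moduli space of semistable bundles of rank $r$ and degree $0$ on $X_0$ which is invariant under a finite index subgroup of the mapping class group is special.*

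To prove it, we observe that the volume of the subvariety is a plurisubharmonic function of the complex structure, hence constant. By Wirtinger's inequality the subvariety is then complex for every complex structure (§6). This determines its tangent spaces (§7).

The use of a semipositive form and of monodromy follows [GH] and [CGHX]. Heights on moduli of bundles were studied by Gasbarri [Ga], and a general construction of canonical heights is proposed in [Zh2]. Our use of Wirtinger's inequality is modeled on [Ve]. Lemma 6.1 and the method of Proposition 6.2 are due to Landesman, Litt and Sawin [LLS]. The zero-dimensional case of Theorem B is contained in a theorem of Landesman and Litt [LL], which we use.

## 1. Quick review of moduli of vector bundles

A finite extension of $K$ multiplies all heights by its degree. So we assume that $X$ has a stable model $f:\mathcal X\to B$, and that the subvarieties under discussion are defined over $K$. Let $\omega$ be the relative dualizing sheaf, $\lambda=\deg f_*\omega$, and $B^\circ$ the set of regular values of $f$.

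Let $\mathcal M_r\to B$ be the relative moduli space of $\omega$-semistable sheaves with the Hilbert polynomial of $\mathcal O^{\oplus r}$ [Si]. It is projective. We write $\mathcal M_r^\circ$ for its part over $B^\circ$, and $F$ for the class of a fiber.

### 1.1 Leaves

Let $\Sigma$ be the closed oriented surface of genus $g$, and $\pi=\pi_1(\Sigma)$. For a compact Lie group $G$, put $R_G=\operatorname{Hom}(\pi,G)/G$. Over a disc $\Omega\subset B^\circ$ with a marking of the fibers, the theorem of [NS] gives a homeomorphism
$$\Omega\times R_{U(r)}\longrightarrow \mathcal M_r|_\Omega .$$
It is holomorphic in the first variable and is a real analytic isomorphism on the stable locus. The images of the sets $\Omega\times\{\rho\}$ are the local *leaves*. Thus $Y$ is isomonodromic when its closure $\mathcal Y\subset\mathcal M_r^\circ$ is a union of leaves. By continuity and analytic continuation, it suffices that $\mathcal Y$ contain the germs of leaves through a dense set of its points.

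For a block diagonal subgroup $U=\prod U(r_i)\subset U(r)$, let $\mathcal M_U^\circ$ be the fiber product of the $\mathcal M_{r_i}^\circ$, and $\mathcal M_U^s$ that of their stable loci. The direct sum map $\mathcal M_U^\circ\to\mathcal M_r^\circ$ is finite. Every irreducible subvariety of $\mathcal M_r^\circ$ is the image, for some $U$, of a subvariety meeting $\mathcal M_U^s$. Any representation of $U$ induces a morphism of moduli spaces which sends leaves to leaves.

### 1.2 Special subvarieties

For a closed subgroup $G\subset U$ with Lie algebra $\mathfrak g$, let $R_U^G$ be the image of $R_G\to R_U$. Let $\mathcal M_U^G$ be the corresponding union of leaves.

**Lemma 1.1.**

1. *$\mathcal M_U^G$ is Zariski closed in $\mathcal M_U^\circ$, and its irreducible components are unions of leaves.*
2. *Let $\rho:\pi\to G$ have dense image. Near each point of the fiber of $R_G\to R_U$ over $[\rho]$, the space $R_G$ is a real analytic manifold with tangent spaces $H^1(\Sigma,\mathfrak g)$. Its dimension is $(2g-2)\dim\mathfrak g+2\dim\mathfrak g^G$.*

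*Proof.* (1) Being reductive, $G_{\mathbb C}$ is the stabilizer of a vector $v$ in some representation $\tau$ of $U_{\mathbb C}$. Holomorphic sections of unitary flat bundles are flat. Hence the holonomy of a polystable $E$ is conjugate into $G_{\mathbb C}$, or equivalently into $G$, exactly when $\tau(E)$ has a section with values in the orbit of $v$. This is a constructible condition. The set $\mathcal M_U^G$ is also closed in the classical topology, because $R_G$ is compact. Finally, a leaf through a point lying on just one component stays in that component.

(2) The closure of the image of any representation in the fiber is a subgroup of $G$ isomorphic to $G$, hence equal to $G$. Its centralizer is therefore the center of $G$. The differential of the relator map $G^{2g}\to[G,G]$ has the largest possible rank $\dim\mathfrak g-\dim\mathfrak g^G$ there (cf. [Go]). The claim follows from the constant rank theorem and the slice theorem. $\square$

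### 1.3 Theta functions

Take $n$ large and then $m\geq 2n$ large, both divisible by $3$. They may depend on $r$. For a family $\mathcal V$ of semistable sheaves, write $D_k=\det f_*(\mathcal V\otimes\omega^k)$. In additive notation,
$$\mathbb L=\frac{(2n-1)D_m-(2m-1)D_n}{2(m-n)}$$
descends to a relatively ample $\mathbb Q$-line bundle on $\mathcal M_r$.

We use the following result of [AK, §7], applied to the tricanonical embeddings of the fibers. For every semistable sheaf $V$ on a fiber, there are an integer $j\ge1$ and a matrix $\gamma$ of local sections of $f_*\omega^{m-n}$ such that
$$\gamma:H^0(V\otimes\omega^n)^{\oplus j(2m-1)}\longrightarrow H^0(V\otimes\omega^m)^{\oplus j(2n-1)}$$
is bijective. Taking $j$ sufficiently divisible, its determinant $\theta_\gamma$ is a generator of $2j(m-n)\mathbb L$ near $[V]$.

We put
$$c=\frac{2mn-m-n+1}{4},\qquad \Theta_r=\mathbb L-r\bigl(c\,(\omega^2)-\lambda\bigr)F .$$

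## 2. Second Chern character and theta height

A point $E\in M_r$ defined over $K'=\mathbb C(B')$ gives a morphism $\sigma_E:B'\to\mathcal M_r$.

**Proposition 2.1.** *The infimum defining $h(E)$ is attained, and*
$$h(E)=\frac{\deg\sigma_E^*\Theta_r}{[K':K]}.$$

*Proof.* Let $\mathcal E$ be a locally free extension of $E$ to a minimal regular model. Its normalized second Chern character is unchanged by pullback to a larger field. By semistable reduction, we may therefore assume that $K'=K$ and that $E$ extends to a flat family $\mathcal V$ of semistable sheaves on $\mathcal X$.

Let $p:\widetilde{\mathcal X}\to\mathcal X$ be the minimal resolution, which is crepant. For a sheaf $\mathcal F$ on either surface, put $d_k(\mathcal F)=\deg\det Rf_*(\mathcal F\otimes\omega^k)$. The Riemann–Roch theorem gives
$$d_k(\mathcal E)=\operatorname{ch}_2(\mathcal E)+\Bigl(k-\frac12\Bigr)c_1(\mathcal E)\cdot\omega+r\Bigl(\frac{k^2-k}{2}(\omega^2)+\lambda\Bigr).\tag{2.1}$$
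So the quantity $H(\mathcal F)=r\lambda-\frac12\bigl(d_0(\mathcal F)+d_1(\mathcal F)\bigr)$ satisfies
$$-\operatorname{ch}_2(\mathcal E)=H(\mathcal E)=H(p_*\mathcal E)+\operatorname{length}R^1p_*\mathcal E\ge H(p_*\mathcal E).$$

Twisting by fibers does not change $H$, so we may assume $p_*\mathcal E\subset\mathcal V$. The cokernel has a filtration whose graded pieces $Q$ are quotients of fibers of $\mathcal V$. Semistability gives $\chi(Q)+\chi(Q\otimes\omega)\ge0$. Hence $H(p_*\mathcal E)\ge H(\mathcal V)$.

The sheaf $\mathcal V$ has pure fibers, so it is reflexive, and $\mathcal X$ has only rational double points. By [AV], $\mathcal E_0=p^*\mathcal V/\text{torsion}$ is locally free and $Rp_*\mathcal E_0=\mathcal V$. Substituting (2.1) for $\mathcal E_0$ in the definition of $\Theta_r$ gives
$$\deg\sigma_E^*\Theta_r=-\operatorname{ch}_2(\mathcal E_0)=H(\mathcal V).$$
This proves both assertions. $\square$

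The proposition also applies to a product family $\mathcal X_b\times T\to T$ with $b\in B^\circ$. Thus the degree of $\Theta_r$ on a curve $T$ in a smooth fiber is $-\operatorname{ch}_2$ of a family of semistable bundles which induces it.

## 3. Donaldson's Lagrangian and the canonical height

### 3.1 The Betti form

Let $\mathcal E$ be a holomorphic bundle on a smooth family of curves $f$. Let $k$ be a smooth Hermitian metric which is flat on every fiber, and put
$$\eta=-f_*\operatorname{ch}_2(\mathcal E,k).$$
For any other smooth metric $k_0$, the Bott–Chern formula (cf. [Mo, §6]) gives
$$\eta=-f_*\operatorname{ch}_2(\mathcal E,k_0)+dd^cu,\qquad u(t)=\frac{1}{2\pi}DL(\mathcal E_t,k_t,k_{0,t}),\tag{3.1}$$
where $DL$ is Donaldson's Lagrangian. Flat metrics minimize $DL$. So $u\le0$, and $\eta$ does not depend on the choice of the fiberwise flat metric $k$.

Take a coordinate $t$ on a one-dimensional base and a coordinate $z$ on the fibers. The curvature of $k$ has the form
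$$a\,dt\wedge d\bar z+a^*\,dz\wedge d\bar t+a_0\,dt\wedge d\bar t .$$
By the Bianchi identity, $a\,d\bar z$ is closed on each fiber, hence harmonic. Up to sign it represents the derivative of the holonomy along $\partial/\partial t$. We obtain
$$\eta=\frac{1}{4\pi^2}\Bigl(\int_{\mathcal X_t}\operatorname{tr}(aa^*)\,\sqrt{-1}\,dz\wedge d\bar z\Bigr)\sqrt{-1}\,dt\wedge d\bar t .$$

Applied to local universal families, this defines a semipositive form $\eta$ on $\mathcal M_U^s$ whose kernel is the tangent line to the leaves. On each fiber it is the Atiyah–Bott Kähler form. This is a constant multiple of the cup product on $H^1(\Sigma,\mathfrak u)$, where $\mathfrak u=\operatorname{Lie}U$.

Let $E\in M_r$, with all its stable summands defined over $K'$. Outside a finite subset of $B'$ these summands have stable fibers, so $\eta$ is defined there. From now on we *define*
$$\hat h(E)=\frac{1}{[K':K]}\int_{B'}\eta .$$
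We will see in §4 that this is the limit of Theorem A. The first Chern form of $\mathcal E\oplus\mathcal E^\vee$ vanishes, so multiplicativity of the Chern character gives
$$\hat h(\tau_N(E))=c_N\hat h(E),\qquad \frac{\operatorname{rk}\tau_N(E)}{c_N}=\frac rN .\tag{3.2}$$

### 3.2 The lower bound

**Lemma 3.1.** *Let $T$ be a compact Riemann surface, $S\subset T$ a finite set, and $\alpha$ a smooth integrable real $(1,1)$-form on $T\setminus S$. Let $v\not\equiv-\infty$ be locally the sum of a subharmonic and a smooth function on $T\setminus S$, with $dd^cv\ge-\alpha$. Suppose that*
$$v\le (a_s+o(1))\log|t|^{-2}$$
*in a local coordinate $t$ at each $s\in S$. Then $\int\alpha\ge-\sum a_s$.*

*Proof.* Take disjoint coordinate discs $|t|\leq1$. Let $\phi$ be equal to $1$ outside them, and to $\max\{0,1-L^{-1}\log|t|^{-2}\}$ inside them. Write $\mu(x)$ for the sum over $S$ of the means of $v$ on the circles $\log|t|^{-2}=x$. Green's formula gives
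$$-\int\phi\,\alpha\le\int\phi\,dd^cv=\frac{\mu(L)-\mu(0)}{L}.$$
Now let $L\to\infty$. $\square$

**Proposition 3.2.** *We have $0\le\hat h(E)\le h(E)$. In particular $\Theta_r$ is nef.*

*Proof.* Let $\mathcal E$ be a locally free extension of $E$, and $k_0$ a smooth metric on $\mathcal E$ over the whole surface. The form $\alpha_0=-f_*\operatorname{ch}_2(\mathcal E,k_0)$ is integrable, with integral $-\operatorname{ch}_2(\mathcal E)$.

Let $0\le\chi\le1$ be a smooth function with compact support in the set where $\eta$ is defined. By (3.1), $dd^cu\ge\chi\eta-\alpha_0$ and $u\le 0$. Lemma 3.1 gives $\int\chi\eta\le-\operatorname{ch}_2(\mathcal E)$, and we let $\chi$ increase to $1$. Nefness follows from Proposition 2.1 and relative ampleness. $\square$

## 4. Asymptotic behavior of Quillen metrics

Give the smooth fibers their hyperbolic metrics, and polystable bundles their flat metrics. We obtain a Quillen metric $\|\cdot\|_Q$ on $\mathbb L$ over $\mathcal M_r^\circ$. It is well defined because automorphisms of a polystable bundle act trivially on $\mathbb L$.

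Put $\kappa=f_*(c_1(\omega)^2)$. By Wolpert [Wo], $\kappa\ge0$ and $\int_{B^\circ}\kappa=(\omega^2)$. On every family with a smooth fiberwise flat metric, the curvature theorem of [BGS] gives
$$c_1(\mathbb L,\|\cdot\|_Q)=\eta+r\Bigl(c-\frac1{12}\Bigr)\kappa .\tag{4.1}$$
This is the computation of (2.1), with $\kappa/12$ in place of $\lambda$.

Fix a continuous metric $\|\cdot\|_0$ on $\mathbb L$ over all of $\mathcal M_r$. The point of the next lemma is that $a$ is independent of $r$, $m$ and $n$.

**Lemma 4.1.** *The metric $\|\cdot\|_Q$ is continuous on $\mathcal M_r^\circ$. There is a constant $a$, depending only on $f$, such that near each critical value $t=0$ of $f$,*
$$\log\frac{\|\cdot\|_Q^2}{\|\cdot\|_0^2}\le (ra+o(1))\log|t|^{-2}$$
*uniformly on the fibers of $\mathcal M_r^\circ$.*

*Proof.* Let $V$ have holonomy $\rho$. For $k\ge2$, the regularized determinant of the Laplacian on $V\otimes\omega^k$ is $Z(k,\rho)$ times a positive constant depending only on $g,k,r$ (see [Fa]). Here $Z$ is the Selberg zeta function,
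$$\log Z(k,\rho)=-\sum_{\delta}\sum_{i\ge1}\frac{\operatorname{tr}\rho(\delta^i)}{i}\,\frac{e^{-ik\ell(\delta)}}{1-e^{-i\ell(\delta)}},$$
and $\delta$ runs over the oriented primitive closed geodesics. This series and the $L^2$-norms of the $\theta_\gamma$ are continuous on $\Omega\times\operatorname{Hom}(\pi,U(r))$, which proves the first assertion.

Since $|\operatorname{tr}\rho|\le r$, we have
$$|\log Z(k,\rho)|\le r\,|\log Z(2,\mathbf 1)| .$$
There are at most $6g-6$ geodesics $\delta$ of length at most $2\operatorname{arcsinh}1$. Each contributes at most $\pi^2/(6\ell(\delta))$ to $|\log Z(2,\mathbf 1)|$, and $1/\ell(\delta)=O(\log|t|^{-1})$. Apart from their iterates, there are at most $(g-1)e^{L+6}$ closed geodesics of length at most $L$ [Bu, Theorem 6.6.4]. These contribute $O(1)$. Hence
$$|\log Z(2,\mathbf 1)|\le a'\log|t|^{-2}$$
near $t=0$, with $a'$ depending only on $f$.

Now take a local generator $\theta_\gamma$ as in 1.3. By the estimates for the hyperbolic metric on collars [Wo], the entries of $\gamma$ have supremum norm $O\bigl((\log|t|^{-1})^{m-n}\bigr)$. The same bound holds for the $L^2$ operator norm of $\gamma$. So $\log\|\theta_\gamma\|^2_{L^2}\le o(\log|t|^{-2})$, uniformly in $\rho$. Therefore
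$$\frac{\log\|\theta_\gamma\|_Q^2}{2j(m-n)}\le\Bigl(\frac{m+n}{m-n}\,ra'+o(1)\Bigr)\log|t|^{-2}.$$
Finitely many such generators cover the compact fiber of $\mathcal M_r$ over $t=0$. As $m\ge 2n$, we may take $a=3a'$. $\square$

Put
$$C=\lambda-\frac{(\omega^2)}{12}+a\cdot\#(B\setminus B^\circ).$$

**Pro位position 4.2.**

1. *We have $h(E)\le\hat h(E)+Cr$ for every $E\in M_r$.*
2. *Let $W\subset\mathcal M_r$ be the closure of an isomonodromic subvariety. Then $(\Theta_r-xF)|_W$ is not big for any rational $x>Cr$.*

*Proof.* (1) Choose a smooth metric $\|\cdot\|_1$ on $\sigma_E^*\mathbb L$, and put $v=\log(\|\cdot\|_Q^2/\|\cdot\|_1^2)$. Outside a finite set, $v$ is smooth and $dd^cv=-\alpha$, where
$$\alpha=\eta+r\Bigl(c-\frac1{12}\Bigr)\kappa-c_1(\|\cdot\|_1).$$
This form is integrable by Proposition 3.2. The function $v$ is locally bounded over $B^\circ$, and Lemma 4.1 bounds it near the remaining points. Lemma 3.1 gives
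$$\frac{\deg\sigma_E^*\mathbb L}{[K':K]}\le\hat h(E)+r\Bigl(c-\frac1{12}\Bigr)(\omega^2)+ra\cdot\#(B\setminus B^\circ).$$
We conclude by Proposition 2.1.

(2) Represent $\Theta_r-xF$ as $\mathbb L-A$, where $A$ is a $\mathbb Q$-line bundle on $B$ of degree $r(c(\omega^2)-\lambda)+x$, with a smooth metric. Suppose that $s$ is a nonzero section of $j(\mathbb L-A)$ on $W$. For $b\in B^\circ$ put
$$v(b)=\frac1j\max_{y\in W_b}\log\|s(y)\|^2 .$$

Over a disc, $W$ is a union of a compact family of leaves, and $\eta$ vanishes on each of them. By (4.1), the restriction of $j^{-1}\log\|s\|^2$ to a leaf is either identically $-\infty$ or has $dd^c\geq-\alpha$, where
$$\alpha=r\Bigl(c-\frac1{12}\Bigr)\kappa-c_1(A).$$
The upper semicontinuous maximum $v$ satisfies the same inequality. Lemmas 4.1 and 3.1 give
$$r\Bigl(\lambda-\frac{(\omega^2)}{12}\Bigr)-x\ge-ra\cdot\#(B\setminus B^\circ),$$
that is, $x\le Cr$. $\square$

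*Proof of Theorem A.* Propositions 3.2 and 4.2 give the inequalities. Applying them to $\tau_N(E)$ and using (3.2), we get
$$0\le\frac{h(\tau_N(E))}{c_N}-\hat h(E)\le\frac{Cr}{N}.\tag{4.2}$$
This identifies $\hat h$ with the limit. $\square$

If $f$ is smooth, then $C=0$ and $\hat h=h$.

## 5. Small points and isomonodromic subvarieties

We use Siu's criterion [La, Theorem 2.2.15]. If $L$ and $F$ are nef classes on a projective variety of dimension $d+1$, and $x>0$ satisfies $(L^{d+1})>(d+1)x\,(L^d\cdot F)$, then $L-xF$ is big.

**Theorem 5.1.** *An irreducible closed subvariety $Y\subset M_r$ has dense small points if and only if it is isomonodromic.*

*Proof.* Put $d=\dim Y$ and $R=(2r)^N$.

*Suppose that $Y$ is not isomonodromic.* As in 1.1, lift it to a subvariety $\mathcal Y\subset\mathcal M_U^\circ$ which meets $\mathcal M_U^s$ and has geometrically irreducible generic fiber. The lift is not a union of leaves. So there is a smooth point $y$ of $\mathcal Y\cap\mathcal M_U^s$ at which the leaf is not tangent to $\mathcal Y$. Then $\eta|_{\mathcal Y}$ is a Kähler form near $y$. By Lelong's inequality, there is $\varepsilon>0$ such that
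$$\int_T\eta\ge\varepsilon\operatorname{mult}_yT\tag{5.1}$$
for every irreducible closed curve $T\subset\mathcal Y\cap\mathcal M^s_U$ through $y$.

Choose a projective compactification $W_N$ of $\mathcal Y$ on which $\tau_N$ extends to a morphism $W_N\to\mathcal M_R$. Put
$$L_N=\tau_N^*\Theta_R/c_N .$$
This class is nef. By Propositions 2.1 and 3.2 and formula (3.2),
$$(L_N\cdot\overline T)\ge\int_T\eta$$
for every curve in (5.1). If $T$ is vertical, we apply those propositions to the product family. Hence the Seshadri constant of $L_N$ at $y$ is at least $\varepsilon$, and
$$(L_N^{d+1})\ge\varepsilon^{d+1}.$$

On a curve in a smooth fiber, $L_N$ and $\Theta_r$ have the same degree. Indeed, $\tau_N$ preserves semistability and multiplies $\operatorname{ch}_2$ by $c_N$. So $D=(L_N^d\cdot F)$ is a positive number independent of $N$.

Fix a rational number $x$ with $0<x<\varepsilon^{d+1}/((d+1)D)$, and then $N$ with $Cr/N<x/2$. By Siu's criterion, a multiple of $L_N-xF$ is effective. Every point $E$ outside the image of that divisor satisfies $h(\tau_N(E))/c_N\ge x$. By (4.2), it satisfies $\hat h(E)\ge x/2$. Thus $Y$ does not have dense small points.

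*Suppose that $Y$ is isomonodromic.* Then so is $\tau_N(Y)$. Let $W\subset\mathcal M_R$ be its closure, of dimension $e+1\le d+1$. Proposition 4.2(2) and Siu's criterion give
$$(\Theta_R^{e+1}\cdot W)\le(e+1)\,CR\,(\Theta_R^e\cdot F\cdot W).$$
The class $\Theta_R+F$ is ample, since $\Theta_R$ is nef and relatively ample. General complete intersections of $e$ divisors in a multiple of it define a dense set of points of $\tau_N(Y)$. These points have height
$$h=\frac{(\Theta_R\cdot(\Theta_R+F)^e\cdot W)}{(F\cdot\Theta_R^e\cdot W)}\le(d+1)CR+d .$$
Their preimages are dense in $Y$, and by (4.2) they satisfy
$$\hat h\le\frac{(d+1)Cr}{N}+\frac d{c_N}.$$
The right side tends to zero as $N\to\infty$. $\square$

## 6. Hodge structures over Teichmüller space

Let $\mathcal T$ be the Teichmüller space of $\Sigma$. For $b\in\mathcal T$, let $X_b$ be the corresponding curve and $\omega_b$ its canonical bundle. In this section and the next, we assume $g\ge\max\{3,r^4\}$.

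The following lemma is from [LLS]. We include its short proof.

**Lemma 6.1.** *Let $\mathbb V$ be an irreducible unitary local system on $\Sigma$ which is trivial or has rank $k$ with $g\ge2k+2$. Let $V_b$ be the associated bundle on $X_b$. Then $V_b\otimes\omega_b$ is globally generated for all $b$ outside a proper analytic subset of $\mathcal T$.*

*Proof.* We may assume that $\mathbb V$ is nontrivial. Generation fails at $x$ exactly when $H^0(V_b^\vee(x))\ne0$. If this happens for every $b$, then over some open subset of $\mathcal T$ we can choose $x$ and a nonzero $s\in H^0(V_b^\vee(x))$ holomorphically in $b$.

Differentiate $s$ with the flat connection on the total space. For $\alpha\in H^0(V_b\otimes\omega_b(-2x))$, the pairing $\langle ds,\alpha\rangle$ lifts the quadratic differential $\langle d_{X_b}s,\alpha\rangle$ to a section of $\Omega^1_{\rm total}|_{X_b}\otimes\omega_b$. The obstruction to such a lift is the dual of the Kodaira–Spencer map, which is injective. Hence $\langle d_{X_b}s,\alpha\rangle=0$.

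As $s$ has a pole, $d_{X_b}s\ne0$. So all sections of $V_b\otimes\omega_b(-2x)$ lie in a subbundle of rank $k-1$, whose Harder–Narasimhan slopes are at most $2g-4$. The Riemann–Roch theorem and Clifford's theorem for semistable bundles [BGN] give
$$k(g-3)\le(k-1)(g-1).$$
This says that $g\le2k+1$, a contradiction. $\square$

Call a real orthogonal local system $\mathbb U$ *small* if every irreducible constituent of $\mathbb U_{\mathbb C}$ is trivial or has rank at most $r^2-1$. This holds for the summands of $\mathfrak u$, with $\pi$ acting through any representation into $U\subset U(r)$.

Let $q$ be the bilinear form of $\mathbb U$, and $\mathcal U$ the associated holomorphic bundle. The space $H^1(\Sigma,\mathbb U)$ carries a polarized variation of Hodge structure of weight one over $\mathcal T$, with $H^{1,0}=H^0(\mathcal U\otimes\omega_b)$. We denote its Hodge star by $J_b$. The derivative of the period map is dual to
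$$\operatorname{Sym}^2H^{1,0}\longrightarrow H^0(\omega_b^2),\qquad \alpha\cdot\alpha'\longmapsto q(\alpha,\alpha').\tag{6.1}$$

**Proposition 6.2.** *Let $\mathbb U$ be small.*

1. *A real subspace $A\subset H^1(\Sigma,\mathbb U)$ which is stable under every $J_b$ equals $H^1(\Sigma,\mathbb A)$ for a local subsystem $\mathbb A\subset\mathbb U$.*
2. *If a finite index subgroup of $\operatorname{Aut}(\pi)$ fixes the monodromy homomorphism of $\mathbb U$, then it fixes no nonzero vector of $H^1(\Sigma,\mathbb U)$.*

*Proof.* By Lemma 6.1, choose $b$ such that $\mathcal U\otimes\omega_b$ is globally generated.

(1) The symplectic complement $A'$ of $A$ is also its orthogonal complement for the Hodge metric. Both subspaces are flat and are Hodge substructures for all $b$. So (6.1) vanishes on $A^{1,0}\times A'^{1,0}$.

The subsheaves of $\mathcal U\otimes\omega_b$ generated by $A^{1,0}$ and $A'^{1,0}$ are therefore $q$-orthogonal, and together they span every fiber. Hence they are complementary subbundles. The projector $e$ onto the first is a holomorphic endomorphism of $\mathcal U$, so it is flat. It is self-adjoint for $q$.

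On $H^{1,0}$, the endomorphism $e$ induces an orthogonal projection. Thus $e-e^*$ kills $H^{1,0}$, and $e=e^*$ by global generation. It follows that $e$ is real, and we take $\mathbb A$ to be its image.

(2) After passing to a subgroup of finite index, the variation descends to a finite cover of the moduli space of pointed curves. By the theorem of the fixed part [Sc], the $(1,0)$-component $\alpha$ of a fixed vector is flat. By (6.1), $q(\alpha,\alpha')=0$ for every $\alpha'\in H^{1,0}$. Global generation gives $\alpha=0$. $\square$

Fix $b_0\in\mathcal T$, and regard $R_U$ as the projective moduli space attached to $X_0=X_{b_0}$. We write $R_U^s$ for its stable locus.

**Proposition 6.3.** *Let $Y\subset R_U$ be an irreducible subvariety which meets $R_U^s$ and is invariant under a finite index subgroup $\Gamma$ of the mapping class group. Let $Y^\circ$ be the smooth locus of $Y\cap R_U^s$. Then for every $y\in Y^\circ$ there is a local subsystem $\mathfrak a_y\subset\mathfrak u$ with*
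$$T_yY=H^1(\Sigma,\mathfrak a_y).$$

*Proof.* Put $d=\dim Y$. Let $\mathrm{Vol}(b)$ be the volume of the real manifold $Y^\circ$ for the Riemannian metric $\eta(\cdot,J_b\cdot)$. We have
$$\mathrm{Vol}(b_0)=\frac1{d!}\int_{Y^\circ}\eta^d .$$
This is finite, because by (4.1) and Lemma 4.1 the form $\eta$ has continuous local potentials on a resolution of $Y$. Hodge norms for different $b$ are comparable, with a constant depending only on the quasiconformal distortion. So $\mathrm{Vol}$ is finite and continuous on $\mathcal T$. It is invariant under $\Gamma$.

We claim that $\mathrm{Vol}$ is plurisubharmonic. It is an integral over $y$ of functions $b\mapsto\|\xi_y\|_b$, where $\xi_y$ generates $\bigwedge^{2d}T_yY$. Along a geodesic of the Siegel space of $H^1(\Sigma,\mathfrak u)$, the function $\|\xi_y\|^2$ is a sum of exponentials with nonnegative coefficients. So $\log\|\xi_y\|$ is convex, hence plurisubharmonic, on that Kähler manifold. The period map is holomorphic, and the claim follows.

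As $g\ge3$, the boundary of the moduli space of curves in its Satake compactification has codimension at least two. The same holds for the normalization of that compactification in the finite cover $\mathcal T/\Gamma$. Therefore two general points of $\mathcal T/\Gamma$ lie on a complete irreducible curve, and $\mathrm{Vol}$ is constant.

The symplectic form $\eta$ does not depend on $b$. So equality holds in Wirtinger's inequality
$$\mathrm{Vol}(b)\ge\frac1{d!}\int_{Y^\circ}\eta^d$$
for every $b$. Thus every $T_yY$ is stable under every $J_b$, and Proposition 6.2(1) applies. $\square$

## 7. Subvarieties invariant under the mapping class group

We need the following theorem of Landesman and Litt [LL, Theorem 1.2.1].

> A representation $\pi\to GL_k(\mathbb C)$ with $k<\sqrt{g+1}$, whose conjugacy class has finite orbit under the mapping class group, has finite image.

**Theorem 7.1.** *Let $Y\subset R_{U(r)}$ be an irreducible subvariety of the moduli space of $X_0$, invariant under a finite index subgroup $\Gamma$ of the mapping class group. Then $Y$ is an irreducible component of $R^G_{U(r)}$ for a closed subgroup $G$, and*
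$$\dim Y=(g-1)\dim\mathfrak g+\dim\mathfrak g^G .$$

*Proof.* We use twice the following remark. A real analytic automorphism of a complex manifold which preserves a complex analytic subset permutes the irreducible components of that subset. Indeed, the smooth locus of each component is a connected real analytic manifold.

**Step 1. Choice of $G$.** By the remark, after shrinking $\Gamma$ we may replace $Y$ by an invariant lift to some $R_U$ which meets $R_U^s$. Choose a closed subgroup $G\subset U$ which is minimal with $Y\subset R_U^G$.

A compact Lie group has only countably many conjugacy classes of closed subgroups. So by Lemma 1.1(1), a very general point of $Y$ is represented by a homomorphism with dense image in $G$.

Near such a point of $Y^\circ$, the set $R_U^G$ is a finite union of real analytic submanifolds. This follows from Lemma 1.1(2) and the injectivity of $H^1(\Sigma,\mathfrak g)\to H^1(\Sigma,\mathfrak u)$. Hence a small connected open set $W\subset Y^\circ$ lifts to a real analytic family $\rho_w:\pi\to G$. The local systems of Proposition 6.3 then satisfy $\mathfrak a_w\subset\mathfrak g$. For very general $w$, the subspace $\mathfrak a_w$ is invariant under $G$.

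Write $\mathfrak g=\mathfrak z\oplus[\mathfrak g,\mathfrak g]$, where $\mathfrak z$ is the center. We will show that $\mathfrak a_w=\mathfrak g$ for very general $w$.

**Step 2. The semisimple part.** Let $\mathfrak s\subset[\mathfrak g,\mathfrak g]$ be a minimal nonzero $G$-invariant ideal. Suppose that $\mathfrak a_w$ projects to zero in $\mathfrak s$ for all $w\in W$. Then the character of $\operatorname{Ad}_{\mathfrak s}\circ\rho_w$ is independent of $w$. Let $\sigma$ be this representation.

The representation $\sigma$ is a summand of $\operatorname{End}(\rho_w)$ for all $w\in W$. That is a Zariski closed condition, so $\sigma$ is a summand of $\operatorname{End}(\rho)$ for every $\rho\in Y$. By the invariance of $Y$, so is every $\Gamma$-translate of $\sigma$. Hence $\sigma$ has finite orbit.

Its rank is at most $r^2-1<\sqrt{g+1}$, so it has finite image. This is impossible, since its image is dense in $\operatorname{Ad}_{\mathfrak s}G$. Therefore, for very general $w$, the ideal $\mathfrak a_w$ has nonzero projection to every such $\mathfrak s$. It follows that $\mathfrak a_w\supset[\mathfrak g,\mathfrak g]$.

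**Step 3. The central part.** The homomorphism $\pi\to G/G^0$ is independent of $w$. Let $\pi'$ be its kernel and $X_0'\to X_0$ the corresponding cover. Put $T=G^0/[G^0,G^0]$, a torus of dimension $k\le r$ with Lie algebra $\mathfrak z$. Restriction to $\pi'$ gives a real analytic map
$$\psi:W\longrightarrow \mathbb J=\operatorname{Hom}(\pi',T)\cong\operatorname{Pic}^0(X_0')^k .$$
The image of $d\psi_w$ is $H^1(\Sigma,\mathfrak b_w)$, where $\mathfrak b_w$ is the projection of $\mathfrak a_w$ to $\mathfrak z$.

Choose a representation $\tau$ of $U$ whose restriction to $G^0$ contains the $k$ coordinate characters of $T$. Consider the set of $(E,L_1,\dots,L_k)\in Y\times\mathbb J$ such that every $L_i$ is a summand of the pullback of $\tau(E)$ to $X_0'$. It is Zariski closed and finite over $Y$. The graph of $\psi$ lies in one of its components and contains an open subset of that component. Let $Z\subset\mathbb J$ be the image of the component.

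By the remark, $Z$ is invariant under a finite index subgroup $\Gamma'\subset\operatorname{Aut}(\pi)$ which fixes $\pi\to G/G^0$. On a nonempty open subset of $Z$ in the classical topology, we have $T_zZ=H^1(\Sigma,\mathfrak b_z)$ for a smoothly varying subrepresentation $\mathfrak b_z\subset\mathfrak z$.

We claim that $\mathfrak b_z$ is locally constant. Its derivative is a linear map
$$\phi:T_zZ\longrightarrow\operatorname{Hom}_\pi(\mathfrak b_z,\mathfrak z/\mathfrak b_z).$$
The second fundamental form of $Z$ in the flat torus $\mathbb J$ is $(u,v)\mapsto\phi(u)_*v$. It is symmetric, so each $\phi(u)_*$ vanishes on $\ker\phi$, which has codimension at most $r^2/4$. On the other hand, a nonzero homomorphism of orthogonal local systems induces a map of rank at least $2g-2$ on $H^1$. Since $2g-2>r^2/4$, we get $\phi=0$.

Thus $Z$ is a translate of an abelian subvariety whose Lie algebra is $H^1(\Sigma,\mathfrak b)$, for a fixed $\mathfrak b\subset\mathfrak z$. This is a rational subspace of $\operatorname{Hom}(\pi',\mathfrak z)$, and the values of its elements span $\mathfrak b$. So $\mathfrak b$ is the Lie algebra of a subtorus of $T$. Let $\overline T$ be the quotient torus.

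The image of $Z$ in $\operatorname{Hom}(\pi',\overline T)$ is a single $\pi$-equivariant homomorphism $\chi$, fixed by $\Gamma'$. The equivariant homomorphisms fixed by $\Gamma'$ form a compact Lie group with Lie algebra $H^1(\Sigma,\mathfrak z/\mathfrak b)^{\Gamma'}$. By Proposition 6.2(2) this group is finite, so $\chi$ has finite image. But that image is dense in $\overline T$. Hence $\mathfrak b=\mathfrak z$.

**Step 4. Conclusion.** Steps 2 and 3 give $\mathfrak a_w=\mathfrak g$ for very general $w$. This proves the dimension formula. Now return to the original subvariety $Y\subset R^G_{U(r)}$. By Lemma 1.1(2), the dimension of $R^G_{U(r)}$ at a very general point of $Y$ is at most $\dim Y$. So $Y$ is an irreducible component. $\square$

## 8. Proof of the main theorem and torsion vector bundles

*Proof of the Main Theorem.* Part (1) is Theorem 5.1. By Lemma 1.1(1), special subvarieties are isomonodromic, so they have dense small points for every $X$.

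Conversely, assume the hypotheses of (2), and let $Y$ have dense small points. The monodromy hypothesis is preserved by finite extensions of $K$. By (1), the closure $\mathcal Y\subset\mathcal M_r^\circ$ is a union of leaves. Its general fiber $\mathcal Y_b$ is irreducible and is invariant under the monodromy group.

By Theorem 7.1, $\mathcal Y_b$ is a component of $R^G_{U(r)}$ for some $G$. Moving along the leaves gives $\mathcal Y\subset\mathcal M^G_{U(r)}$, and the two sets coincide near a general point of $\mathcal Y_b$. Hence $Y$ is a component of $M_r^G$. $\square$

In the following corollaries we keep the hypotheses of part (2).

**Corollary 8.1.** *For every closed subset $Y\subset M_r$, there are $\epsilon>0$ and finitely many special subvarieties contained in $Y$ which contain all points of $Y$ of canonical height less than $\epsilon$.*

*Proof.* As $\epsilon$ decreases to $0$, the Zariski closures of the sets $\{E\in Y\mid\hat h(E)<\epsilon\}$ stabilize. Every irreducible component of the resulting set has dense small points. $\square$

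Following [Mo, §10], we say that a bundle is *of torsion type* if it becomes trivial on a finite étale cover. The first assertion below answers the function field form of Question F of [Mo] for these curves.

**Corollary 8.2.**

1. *A polystable bundle $E\in M_r$ has $\hat h(E)=0$ if and only if it is of torsion type.*
2. *If $Y\subset M_r$ is closed and $\dim Y<g-1$, then there is $\epsilon>0$ such that $Y$ has only finitely many points with $\hat h<\epsilon$. They are all of torsion type.*

*Proof.* Apply the Main Theorem to the point $E$, and Corollary 8.1 to $Y$. By the dimension formula of Theorem 7.1, a special subvariety either is a point with finite holonomy or has dimension at least $g-1$. Conversely, a bundle of torsion type has finite holonomy. It is therefore isomonodromic, and its canonical height is zero. $\square$

For example, in rank two with trivial determinant, the special subvarieties are:

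- the whole moduli space;
- the Kummer variety of the Jacobian;
- the images of the Prym varieties of étale double covers;
- the points of torsion type.

For arbitrary monodromy, part (1) reduces the description of subvarieties with dense small points to the following question, which we leave open.

**Question 8.3.** What are the isomonodromic subvarieties of $M_r$ when the monodromy group has infinite index, or when $r$ is large compared with $g$?

## References

[AK] L. Álvarez-Cónsul and A. King, *A functorial construction of moduli of sheaves*, Invent. Math. **168** (2007), 613–666.

[AV] M. Artin and J.-L. Verdier, *Reflexive modules over rational double points*, Math. Ann. **270** (1985), 79–82.

[BGS] J.-M. Bismut, H. Gillet and C. Soulé, *Analytic torsion and holomorphic determinant bundles I, II, III*, Comm. Math. Phys. **115** (1988).

[BGN] L. Brambila-Paz, I. Grzegorczyk and P. E. Newstead, *Geography of Brill–Noether loci for small slopes*, J. Algebraic Geom. **6** (1997), 645–669.

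[Bu] P. Buser, *Geometry and spectra of compact Riemann surfaces*, Birkhäuser, 1992.

[CGHX] S. Cantat, Z. Gao, P. Habegger and J. Xie, *The geometric Bogomolov conjecture*, Duke Math. J. **170** (2021), 247–277.

[Fa] J. Fay, *Kernel functions, analytic torsion, and moduli spaces*, Mem. Amer. Math. Soc. **96** (1992), no. 464.

[Ga] C. Gasbarri, *Heights of vector bundles and the fundamental group scheme of a curve*, Duke Math. J. **117** (2003), 287–311.

[GH] Z. Gao and P. Habegger, *Heights in families of abelian varieties and the geometric Bogomolov conjecture*, Ann. of Math. **189** (2019), 527–604.

[Go] W. Goldman, *The symplectic nature of fundamental groups of surfaces*, Adv. Math. **54** (1984), 200–225.

[KS] T. Koberda and R. Santharoubane, *Quotients of surface groups and homology of finite covers via quantum representations*, Invent. Math. **206** (2016), 269–292.

[La] R. Lazarsfeld, *Positivity in algebraic geometry I*, Springer, 2004.

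[LL] A. Landesman and D. Litt, *Canonical representations of surface groups*, Ann. of Math. **199** (2024), 823–897.

[LLS] A. Landesman, D. Litt and W. Sawin, *Big monodromy for higher Prym representations*, Geom. Topol. **29** (2025).

[Mo] A. Moriwaki, *Inequality of Bogomolov–Gieseker type on arithmetic surfaces*, Duke Math. J. **74** (1994), 713–761; alg-geom/9305005, whose numbering we follow.

[NS] M. S. Narasimhan and C. S. Seshadri, *Stable and unitary vector bundles on a compact Riemann surface*, Ann. of Math. **82** (1965), 540–567.

[Sc] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. **22** (1973), 211–319.

[Si] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety I*, Publ. Math. IHÉS **79** (1994), 47–129.

[Ul] E. Ullmo, *Positivité et discrétion des points algébriques des courbes*, Ann. of Math. **147** (1998), 167–179.

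[Ve] M. Verbitsky, *Tri-analytic subvarieties of hyperkähler manifolds*, Geom. Funct. Anal. **5** (1995), 92–104.

[Wo] S. Wolpert, *The hyperbolic metric and the geometry of the universal curve*, J. Differential Geom. **31** (1990), 417–472.

[XY] J. Xie and X. Yuan, *Geometric Bogomolov conjecture in arbitrary characteristics*, Invent. Math. **229** (2022), 607–637.

[Zh1] S.-W. Zhang, *Equidistribution of small points on abelian varieties*, Ann. of Math. **147** (1998), 159–165.

[Zh2] S.-W. Zhang, *Heights and energies of nef line bundles. II. Fibrations over curves*, arXiv:2611.23739.
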